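\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\tf}{t_{\mathbf f}}
\newcommand{\xf}{x_{\mathbf f}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\fd}{\mathfrak d}

\begin{document}

\title[Relaxation of large Boltzmann solutions]{Quantitative relaxation of large solutions of the Boltzmann equation with diffuse reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cutoff Boltzmann equation in a smooth bounded domain with an isothermal diffusely reflecting wall, for arbitrary data of finite relative entropy $H_0$. We prove that every renormalized solution spends a total time of at most $\exp(C(1+H_0)/\e)$ at $L^1$-distance more than $\e$ from equilibrium. For hard spheres we prove that the relative entropy decays \textit{exponentially} whenever the mass and energy densities are bounded, with no assumption of regularity, positivity or higher moments. Both results come from the mixing of stochastic cycles on the wall, applied to the square root of the solution.
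\end{abstract}

\section{Introduction and main results}

A basic question of kinetic theory is how fast a gas relaxes when it starts far from equilibrium. In this paper we take up this question for a gas enclosed by a thermalizing wall. Let $\Om\subset\R^3$ be bounded, open and connected, with smooth boundary and outward normal $n$. Convexity is not required. We consider the \textit{Boltzmann equation}
\begin{equation}\label{eq}
\p_tF+v\cdot\nabla_xF=Q(F,F):=\iint_{\R^3\times\mathbb S^2}B\,(F'F_*'-FF_*)\dd\omega\dd v_*,\qquad F|_{t=0}=F_0 .
\end{equation}
Here $F_*,F',F'_*$ are the values of $F$ at $v_*$, $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\omega$ and $v_*'=v+v_*-v'$. The kernel $B\ge0$ is a function of $|v-v_*|$ and $\omega\cdot(v-v_*)$. With $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\jv=(1+|v|^2)^{1/2}$, we assume
\begin{equation}\label{kernel}
\iint_{\R^3\times\mathbb S^2} B\,\mu(v)\dd\omega\dd v\le C_B\langle v_*\rangle^2 .
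\end{equation}
This covers the hard and soft potentials with angular cutoff, in particular hard spheres, $B=B_0|v-v_*|$. Let $\gamma_\pm=\{(x,v)\in\p\Om\times\R^3:\pm n(x)\cdot v>0\}$ and $c_\mu=\sqrt{2\pi}$. We impose the \textit{diffuse reflection} condition
\begin{equation}\label{bc}
F=\mu(v)J(t,x)\ \text{ on }\gamma_-,\qquad J(t,x):=c_\mu\int_{n\cdot v>0}F(t,x,v)\,(n\cdot v)\dd v .
\end{equation}
We normalize $\iint F_0\dd x\dd v=|\Om|$. Any positive mass reduces to this case by multiplying $F$ and $B$ by constants, so neither the mass nor the Knudsen number is restricted.

Set $g=F/\mu$ and $h(z)=z\log z-z+1$. On $\{n(x)\cdot v>0\}$ define the probability measure $\mathrm d\sigma_x=c_\mu\mu\,(n\cdot v)\dd v$, so that $J=\int g\dd\sigma_x$. The relative entropy and its dissipation are
\begin{gather*}
H(t)=\iint_{\Om\times\R^3}h(g)\mu\dd x\dd v,\qquad \mathcal D(t)=\int_\Om D\dd x+\int_{\p\Om}E\dd S,\\
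D=\frac14\iiint B(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\dd\omega\dd v_*\dd v,\qquad
E=\frac1{c_\mu}\Big(\int h(g)\dd\sigma_x-h(J)\Big)=\frac J{c_\mu}\int h\Big(\frac gJ\Big)\dd\sigma_x .
\end{gather*}
The wall term $E$ is the Darroz\`es--Guiraud information.

\begin{definition}\label{def:sol}
Let $F_0\geq0$ and $H_0:=H(0)<\infty$. A \textit{solution} is a nonnegative $F\in C([0,\infty);L^1(\Om\times\R^3))$ with the following properties.
\begin{itemize}
\item[(S1)] Along almost every characteristic $s\mapsto(s,x+sv,v)$, $F$ is absolutely continuous with derivative $Q(F,F)$. Its end values are $F_0$ or the traces of $F$ on $\gamma_\pm$.
\item[(S2)] $J$ is finite and \eqref{bc} holds almost everywhere.
\item[(S3)] For all $t\ge0$, $\iint F(t)\dd x\dd v=|\Om|$ and $H(t)+\int_0^t\mathcal D\le H_0$.
\end{itemize}
\end{definition}

For hard spheres, and more generally for the cutoff kernels of DiPerna and Lions \cite{DL}, every such $F_0$ launches a global renormalized solution satisfying (S2) and (S3). This is Mischler's theorem \cite{Mi}; see \cite{MS} and \cite[Ch.~2]{SR} for this form of the entropy inequality. Renormalized solutions satisfy (S1), because $\log(1+F)$ solves a transport equation whose right side is integrable for bounded $t$ and $v$. We use nothing about them beyond (S1)--(S3).

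Earlier work on the large time behavior is of three kinds. For general data, convergence to equilibrium was obtained by compactness, without any rate, by Desvillettes \cite{De} and, for the diffuse wall and in strong $L^1$, by Arkeryd and Nouri \cite{AN}. Near equilibrium the convergence is exponential, by Guo's $L^2$-$L^\infty$ theory \cite{Guo} and its extensions \cite{EGKM,BG,Me}. Duan and Wang \cite{DW} allow large amplitudes, provided that the initial perturbation is small in $L^2$. Finally, there are conditional results for large data. Desvillettes and Villani \cite{DV} proved the rate $O(t^{-\infty})$ for solutions that are uniformly bounded in all weighted Sobolev spaces and uniformly bounded from below; the diffuse wall is treated in \cite{Vi}. On the torus this was improved to an exponential rate in \cite{GMM}. Without cutoff, and again on the torus, Imbert and Silvestre \cite{IS} deduced the hypotheses of \cite{DV} from bounds on the mass, energy and entropy densities.

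Two problems are left by these works. The first is to give \textit{any} quantitative form of the convergence for large data without a priori assumptions. The second is to obtain a rate from macroscopic bounds alone in the cutoff case, where there is no smoothing. The second problem is especially relevant in bounded domains, since solutions there can be discontinuous \cite{Kim}, and can lack second derivatives even if the domain is convex \cite{GKTT}. To our knowledge both problems were open. We answer them for the diffuse wall.

\begin{theorem}\label{thm1}
Assume \eqref{kernel}. There is $C=C(\Om,C_B)$ such that every solution satisfies, for $0<\e\le1$,
\begin{equation}\label{main1}
\big|\{t\ge0:\|F(t)-\mu\|_{L^1_{x,v}}>\e\}\big|\le\exp\Big(\frac{C(1+H_0)}\e\Big).
\end{equation}
Moreover $\|F(t)-\mu\|_{L^1_{x,v}}\to0$ as $t\to\infty$, and
\begin{equation}\label{main1b}
\frac1t\int_0^t\|F(s)-\mu\|_{L^1_{x,v}}\dd s\le\frac{C(1+H_0)}{\log t}\qquad\text{for all }t\ge2 .
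\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $B=B_0|v-v_*|$ with $B_0>0$. Let $F$ be a solution such that
\begin{equation}\label{K}
\int_{\R^3}(1+|v|^2)F(t,x,v)\dd v\le K\qquad\text{for a.e. }(t,x)\in\R_+\times\Om .
\end{equation}
There are $\lambda,C>0$, depending only on $\Om$, $B_0$ and $K$, such that
\begin{equation}\label{main2}
\frac1{2|\Om|}\|F(t)-\mu\|^2_{L^1_{x,v}}\le H(t)\le H_0\,e^{-\lambda(t-t_*)}\quad\text{for all }t\ge0,\qquad t_*:=e^{C(1+H_0)} .
\end{equation}
\end{theorem}

\begin{remark}
The order of \eqref{main1} in $\e$ cannot be improved in the class \eqref{kernel}, which contains $B=0$. Take $F_0=(1-\e)\mu+\e|\Om|\mathbf 1_S/|S|$, where $S$ is the product of a fixed ball compactly contained in $\Om$ with $\{|v|<e^{-1/\e}\}$. Then $H_0$ is bounded as $\e\to0$. Under free transport the particles of $S$ do not reach the wall before a time of order $e^{1/\e}$, and until then $\|F(t)-\mu\|_{L^1_{x,v}}\ge\e|\Om|/2$ for small $\e$. We do not claim that \eqref{main1} is optimal for hard spheres.
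\end{remark}

\begin{remark}
Theorem \ref{thm1} is unconditional, but it bounds the measure of the exceptional times and not the last of them. Theorem \ref{thm2} holds at every time, but \eqref{K} is an assumption, which is not known for general large data. It requires no bound on $F$ in $L^p$ for $p>1$, no control of vacuum or of the entropy density, and no moment of order above two.
\end{remark}

\noindent\textbf{Notations.} We write $A\lesssim A'$ for $A\le CA'$, where $C$ depends only on $\Om$ and $C_B$. When \eqref{K} is assumed, $C$ may also depend on $B_0$ and $K$. It never depends on $H_0$. We set $d_\Om=\operatorname{diam}\Om$, $\mathrm d\gamma=|n\cdot v|\dd S_x\dd v$, $z_\pm=\max(\pm z,0)$, $\log_+=(\log)_+$, and
\[
a=\sqrt J,\qquad \delta(s,t)=\int_s^t\mathcal D .
\]
The forward and backward exit times of $(x,v)$ are $\tf$ and $\tb$, and the exit points are $\xf=x+\tf v$ and $\xb=x-\tb v$.

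\subsection{Mixing on the wall via stochastic cycles}
Our starting point is the work of Jin and Kim \cite{JK} on free transport with the condition \eqref{bc}; see also \cite{AG,KLT,Be}. They follow the stochastic cycles of \cite{Guo} and use the change of variables $v\mapsto(\tb,\xb)$ at successive bounces. In this way a random velocity becomes a random time and position on the wall. The result is a Doeblin lower bound, up to an \textit{unreachable defect} made of slow particles, and further bounces upgrade $L^1$ information to pointwise information. We use each of these ideas. As our problem is nonlinear, we first recast the lower bound as a Poincar\'e inequality, which does not refer to any equation. Let
\[
\mathcal Z=\{(s,x,v)\in[0,6]\times\gamma_-:\ \tf\ge1,\ s+\tf\le6\}.
\]

\begin{lemma}\label{lem:P}
For $p\in\{1,2\}$ and every measurable $\phi:[0,6]\times\p\Om\to\R$,
\begin{equation}\label{P}
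\inf_{c\in\R}\int_0^2\!\!\int_{\p\Om}|\phi-c|^p\dd S\dd s\lesssim\mathcal P_p(\phi):=\int_{\mathcal Z}|\phi(s+\tf,\xf)-\phi(s,x)|^p\mu\dd\gamma\dd s .
\end{equation}
\end{lemma}

We apply this to $\phi=a$. The point is that $\sqrt F$ solves the \textit{free} transport equation up to an error controlled by the entropy dissipation, however large $F$ is. Define
\[
q=\sqrt{F'F_*'}-\sqrt{FF_*},\qquad \fd=\iint Bq^2\dd\omega\dd v_*,\qquad\nu=\iint BF_*\dd\omega\dd v_* .
\]

\begin{lemma}\label{lem:char}
Along almost every characteristic, for $s_1<s_2$,
\begin{equation}\label{char}
\big|\sqrt{F(s_2)}-\sqrt{F(s_1)}\big|\le\Big(\int_{s_1}^{s_2}\fd\dd s\Big)^{1/2}+\int_{s_1}^{s_2}\sqrt{\nu\fd}\dd s .
\end{equation}
\end{lemma}

The splitting of $Q$ behind this lemma comes from the theory of hydrodynamic limits \cite{GS}. For linear equations, a related method based on following trajectories is developed in \cite{DHHM}.

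\subsection{An $L^1$-estimate with an unreachable defect}
The two lemmas show that $\sqrt g$ is nearly constant on the particles that have met the wall recently. Put
\[
\kappa(t)=\min_{c\ge0}\iint_{\Om\times\R^3}\big|\sqrt{g(t)}-c\big|\,\mu\dd x\dd v .
\]

\begin{proposition}\label{prop1}
For every integer $T\ge1$ and every $t\ge T$,
\begin{equation}\label{window}
\kappa(t)\lesssim T^{-3/2}+T^2\sqrt{(1+H_0)\,\delta(t-T,t+6)} .
\end{equation}
\end{proposition}

The term $T^{-3/2}$ is the unreachable defect. Since $\delta(0,\infty)\le H_0$, the proposition gives an algebraic bound on the time during which $\kappa>\e$. The quantity $\kappa$ hardly sees mass that concentrates on a tiny part of phase space. That mass is controlled by the entropy, and this is the only source of the logarithm in Theorem \ref{thm1}.

\subsection{An entropy estimate}
For Theorem \ref{thm2} we need an estimate that is linear in $H$.

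\begin{proposition}\label{prop2}
Under the assumptions of Theorem \ref{thm2}, let $L=d_\Om+8$. There is $\e_0=\e_0(\Om,B_0,K)\in(0,1]$ such that, if $t\ge L$, $\delta(t-L,t+L)\le\e_0$ and $\|F(t)-\mu\|_{L^1_{x,v}}\le\e_0$, then
\begin{equation}\label{EEP}
\int_t^{t+1}H(s)\dd s\lesssim\delta(t-L,t+L).
\end{equation}
\end{proposition}

Collisions alone cannot give such an inequality, because of the energy carried by very fast particles \cite{BC}. We proceed in three stages. First, the $L^1$ control of the wall flux is upgraded to a pointwise lower bound on $F$ for moderate velocities (compare \cite{JK,Br}). Next, collisions with these particles control the slow particles and all of the entropy except the energy of a far tail. Last, a virial identity for the part of $F$ above a wide Maxwellian shows that this energy is carried to the wall.

To iterate \eqref{EEP} we need the entropy inequality between arbitrary times, which is not part of (S3). It follows from \eqref{K}, by an argument in the spirit of Lu's work on the homogeneous equation \cite{Lu}.

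\begin{lemma}\label{lem:id}
Under the assumptions of Theorem \ref{thm2}, $H(t)+\delta(0,t)=H_0$ for all $t\ge0$.
\end{lemma}

Section 2 contains the preliminaries and the proof of Lemma \ref{lem:char}. Section 3 is devoted to Lemma \ref{lem:P}, Proposition \ref{prop1} and Theorem \ref{thm1}. Proposition \ref{prop2}, Lemma \ref{lem:id} and Theorem \ref{thm2} are proved in Section 4.

\section{Preliminaries}

We shall use the elementary inequalities
\begin{equation}\label{elem}
(\sqrt z-1)^2\le h(z)\lesssim(\sqrt z-1)^2\log(e+z),\qquad yz\le h(z)+e^y-1\qquad(z\ge0,\ y\in\R),
\end{equation}
and $(z-z')\log(z/z')\ge4(\sqrt z-\sqrt{z'})^2$. They give
\begin{equation}\label{diss}
\int\fd\dd v\le D,\qquad\int_{n\cdot v>0}\big(\sqrt F-a\sqrt\mu\big)^2(n\cdot v)\dd v\le E .
\end{equation}
Taking $y=\jv^2/4$ in \eqref{elem}, and using \eqref{kernel} and (S3), we also find
\begin{equation}\label{nu}
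\iint\mu\,\nu(t)\dd x\dd v\le C_B\iint\jv^2F(t)\dd x\dd v\lesssim1+H_0 .
\end{equation}
For $\phi\ge0$ we have the standard identities (see e.g. \cite[Section 2]{JK})
\begin{equation}\label{cov}
\iint_{\Om\times\R^3}\phi\dd x\dd v=\int_{\gamma_-}\int_0^{\tf}\phi(x+sv,v)\dd s\dd\gamma,\qquad\int_{\gamma_-}\phi(\xf,v)\dd\gamma=\int_{\gamma_+}\phi\dd\gamma .
\end{equation}
In particular, for each fixed $t$ the injective map $(x,v)\mapsto(t-\tb,\xb,v)$ carries $\mathrm dx\dd v$ to $\mathrm ds\dd\gamma$ on its image.

Call $(x,y)\in\p\Om\times\p\Om$, $x\neq y$, a \textit{regular chord} if the open segment between $x$ and $y$ lies in $\Om$ and is transversal to $\p\Om$ at both ends. This is an open and symmetric condition. Two nonempty open sets $A,A'\subset\p\Om$ form a \textit{regular pair} if $\bar A\times\bar A'$ consists of regular chords. For such a pair and $x\in A$, the change of variables $v=\pm(y-x)/\tau$, with $y\in A'$ and $\tau>0$, gives
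\begin{equation}\label{k}
\mu(v)|n(x)\cdot v|\dd v=\frac{|n(x)\cdot(y-x)|\,|n(y)\cdot(y-x)|}{\tau^5}\,\mu\Big(\frac{y-x}\tau\Big)\dd\tau\dd S_y .
\end{equation}
This is the kernel used in \cite{JK}. It is bounded below by a positive constant on $A\times A'\times[1,6]$. The next lemma replaces convexity. Connectivity statements of this type are familiar for stochastic billiards \cite{CPSV}.

\begin{lemma}\label{lem:geo}
Every point of $\p\Om$ is an endpoint of a regular chord. If $\p\Om$ is the disjoint union of two nonempty compact sets, then some regular chord joins them.
\end{lemma}

\begin{proof}
Fix $x\in\p\Om$. The critical points of the map $\p\Om\setminus\{x\}\ni y\mapsto(y-x)/|y-x|\in\mathbb S^2$ are those with $n(y)\cdot(y-x)=0$. By Sard's theorem some strictly inward direction is a regular value. Following it up to the first boundary point gives a regular chord.

Now let $\p\Om=\Gamma\sqcup\Gamma'$. As $\Om$ is connected, some $z\in\Om$ is equidistant from $\Gamma$ and $\Gamma'$. The largest open ball in $\Om$ centered at $z$ is tangent to $\p\Om$ at a point of $\Gamma$ and at a point of $\Gamma'$. These two points form a regular chord.
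\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:char}}]
By \eqref{diss} and \eqref{nu}, $\fd$ and $\nu$ are integrable along almost every characteristic. Since $F'F_*'-FF_*=q^2+2q\sqrt{FF_*}$, the Cauchy--Schwarz inequality yields
\[
-2k\sqrt F\le Q(F,F)\le2k\sqrt F+\fd,\qquad k:=\sqrt{\nu\fd}.
\]
Let $\epsilon>0$. The left inequality gives $\frac{\mathrm d}{\mathrm ds}\sqrt{F+\epsilon}\ge-k$, which bounds the decrease of $\sqrt F$. The right inequality gives, on $[s_1,s_2]$,
\[
F(s)\le\Phi(s):=\epsilon+F(s_1)+\int_{s_1}^{s_2}\fd+2\int_{s_1}^sk\sqrt F .
\]
Hence $\frac{\mathrm d}{\mathrm ds}\sqrt\Phi\le k$, which bounds the increase of $\sqrt F$. Let $\epsilon\to0$.
\end{proof}

\section{$L^1$-Estimates}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:P}}]
\textbf{Step 1.} Call $X\subset[0,6]\times\p\Om$ \textit{good} if there is $C_X$ such that $\inf_c\int_X|\phi-c|^p\le C_X\mathcal P_p(\phi)$ for all $\phi$. If two good sets meet in a set of positive measure, then their union is good, as we see by comparing the two constants $c$ on the intersection.

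Let $(A,A')$ be a regular pair. Let $I,I'\subset[0,6]$ be intervals with $\inf I'\ge1+\sup I$. By \eqref{k},
\[
\int_{I\times A}\int_{I'\times A'}|\phi(s',y)-\phi(s,x)|^p\le C_{A,A'}\mathcal P_p(\phi).
\]
Take $c=\phi(s',y)$ at a point where the integral in $(s,x)$ is at most its mean, and use the triangle inequality. This shows that $(I\times A)\cup(I'\times A')$ is good. With $I_1=[0,2]$, $I_2=[3,4]$ and $I_3=[5,6]$, the three sets
\[
(I_1\times A)\cup(I_3\times A'),\qquad(I_2\times A)\cup(I_3\times A'),\qquad(I_1\times A')\cup(I_2\times A)
\]
are therefore good, and each overlaps the next. So $I_1\times(A\cup A')$ is good.

\smallskip
\textbf{Step 2.} Fix $x_0\in\p\Om$. Let $\mathcal O$ be the union of all open $A\ni x_0$ for which $I_1\times A$ is good. By Step 1 and Lemma \ref{lem:geo}, every point of $\p\Om$ has an open neighborhood $A$ with $I_1\times A$ good. Hence $\mathcal O$ is nonempty, open and closed. Being compact, it is a finite union of the sets that define it, so $I_1\times\mathcal O$ is good. If $\mathcal O\ne\p\Om$, Lemma \ref{lem:geo} gives a regular pair $(A,A')$ with $A\subset\mathcal O$ and $A'\cap\mathcal O=\emptyset$. Then $I_1\times(\mathcal O\cup A')$ is good, a contradiction.
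\end{proof}

\begin{lemma}\label{lem:wall}
For every $t\ge0$ there is $c\ge0$ with
\begin{equation}\label{wall1}
\int_t^{t+2}\!\!\int_{\p\Om}|a-c|\lesssim\sqrt{(1+H_0)\,\delta(t,t+6)} .
\end{equation}
Under the assumptions of Theorem \ref{thm2}, there is $c\ge0$ with
\begin{equation}\label{wall2}
\int_t^{t+2}\!\!\int_{\p\Om}|a-c|^2\lesssim\delta(t,t+6).
\end{equation}
\end{lemma}

\begin{proof}
To simplify the notation let $t=0$. On $\gamma_-$ we have $\sqrt F=a\sqrt\mu$. So Lemma \ref{lem:char} gives, for a.e. $(s,x,v)\in\mathcal Z$,
\begin{equation}\label{chord}
\sqrt\mu\,|a(s+\tf,\xf)-a(s,x)|\le\big|\sqrt F-a\sqrt\mu\big|(s+\tf,\xf,v)+\Big(\int_s^{s+\tf}\fd\Big)^{1/2}+\int_s^{s+\tf}\sqrt{\nu\fd}.
\end{equation}
By \eqref{cov} and \eqref{diss}, the squares of the first two terms on the right have integrals at most $\delta(0,6)$ over $(\mathcal Z,\mathrm d\gamma\dd s)$.

Multiply \eqref{chord} by $\sqrt\mu$ and integrate over $\mathcal Z$. Since $\int_{\mathcal Z}\mu\dd\gamma\dd s\lesssim1$, the first two terms contribute $O(\sqrt{\delta(0,6)})$. By \eqref{cov} and \eqref{nu}, the third contributes at most
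\[
\int_0^6\!\!\iint\sqrt{\mu\nu\fd}\lesssim\sqrt{(1+H_0)\delta(0,6)} .
\]
This bounds $\mathcal P_1(a)$, and Lemma \ref{lem:P} gives \eqref{wall1}.

Under \eqref{K} we have $\nu\lesssim\jv$. As $|v|\le d_\Om$ and $\tf\le6$ on $\mathcal Z$, the third term of \eqref{chord} is bounded by a multiple of the second. Squaring \eqref{chord} gives $\mathcal P_2(a)\lesssim\delta(0,6)$, and \eqref{wall2} follows.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop1}}]
Let $\Delta=\sqrt{(1+H_0)\delta(t-T,t+6)}$. Apply \eqref{wall1} at the times $t-T+j$, $0\le j<T$. Consecutive intervals overlap, so consecutive constants differ by $O(\Delta)$. Hence there is $c\ge0$ with
\[
\int_{t-T}^t\int_{\p\Om}|a-c|\lesssim T^2\Delta .
\]
If $|v|\ge d_\Om/T$ then $\tb\le T$. By Lemma \ref{lem:char} and \eqref{bc},
\begin{equation}\label{back}
\big|\sqrt F-c\sqrt\mu\big|(t,x,v)\le\sqrt\mu\,|a(t-\tb,\xb)-c|+\Big(\int_{t-\tb}^t\fd\Big)^{1/2}+\int_{t-\tb}^t\sqrt{\nu\fd}.
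\end{equation}
Multiply by $\sqrt\mu$ and integrate over $x\in\Om$ and $|v|\ge d_\Om/T$. For the first term use \eqref{cov}. For the other two use that $x\mapsto x-(t-s)v$ preserves measure, together with the Cauchy--Schwarz inequality, \eqref{diss} and \eqref{nu}. We obtain
\[
\iint_{|v|\ge d_\Om/T}|\sqrt{g(t)}-c|\,\mu\lesssim T^2\Delta+\Delta+\sqrt T\Delta\lesssim T^2\Delta .
\]
Since $\iint\sqrt g\,\mu\le|\Om|$, this also gives $c\lesssim1+T^2\Delta$. For the slow particles, conservation of mass and the Cauchy--Schwarz inequality give
\[
\iint_{|v|<d_\Om/T}(\sqrt{g(t)}+c)\,\mu\lesssim T^{-3/2}+cT^{-3}.
\]
Adding the two estimates proves \eqref{window}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
\textbf{Step 1.} By (S3), $\int_T^\infty\delta(t-T,t+6)\dd t\le(T+6)H_0$. So we have $t\ge T$ and $(1+H_0)\delta(t-T,t+6)\le T^{-7}$ outside a set of times of measure $\lesssim(1+H_0)^2T^8$. At all such times Proposition \ref{prop1} gives $\kappa(t)\lesssim T^{-3/2}$. Choosing $T$ of order $\theta^{-2/3}$, we get
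\begin{equation}\label{alg}
|\{t\ge0:\kappa(t)>\theta\}|\lesssim(1+H_0)^2\theta^{-6}\qquad\text{for }0<\theta\le1 .
\end{equation}
Also $\delta(t-T,t+6)\to0$ as $t\to\infty$ for each fixed $T$. Hence $\kappa(t)\to0$.

\smallskip
\textbf{Step 2.} We claim that
\begin{equation}\label{log}
\kappa(t)\le\theta\le\tfrac12\quad\Longrightarrow\quad\|F(t)-\mu\|_{L^1_{x,v}}\le\frac{C_1(1+H_0)}{\log(1/\theta)},\qquad C_1=C_1(\Om)\ge1 .
\end{equation}
Let $c$ realize $\kappa(t)$; then $c\lesssim1$. The set $S=\{|\sqrt g-c|>\sqrt\theta\}$ satisfies $\iint_S\mu\le\sqrt\theta$. With $y=\frac12\log(1/\theta)$, \eqref{elem} gives
\[
y\iint_SF\le H_0+e^y\sqrt\theta=H_0+1 .
\]
Outside $S$ we have $|g-c^2|\lesssim\sqrt\theta$. Hence $\|F-c^2\mu\|_{L^1_{x,v}}\lesssim\sqrt\theta+(1+H_0)/y$. As $F$ and $\mu$ have equal mass, $|c^2-1|\,|\Om|\le\|F-c^2\mu\|_{L^1_{x,v}}$. This proves \eqref{log}.

\smallskip
\textbf{Step 3.} The convergence $\|F(t)-\mu\|_{L^1_{x,v}}\to0$ follows from Steps 1 and 2. Taking $\theta=\exp(-C_1(1+H_0)/\e)$ in \eqref{alg} and \eqref{log} gives \eqref{main1}.

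For \eqref{main1b}, let $\e=2C(1+H_0)/\log t$, with $C$ from \eqref{main1}. Note that $\|F-\mu\|_{L^1_{x,v}}\le2|\Om|$. If $\e\le1$, the exceptional times have measure at most $\sqrt t$, so the average is at most $\e+2|\Om|t^{-1/2}$. If $\e>1$, it is at most $2|\Om|\e$. We conclude by enlarging $C$.
\end{proof}

\section{Entropy Estimates}

Throughout this section $B=B_0|v-v_*|$. We begin with a lemma in the velocity variable alone. Let $\mathcal A=\{4\le|v|\le5\}$ and $u_c=\sqrt F-c\sqrt\mu$.

\begin{lemma}\label{lem:v}
Let $F=F(v)\ge0$ satisfy $\int\jv^2F\dd v\le K$, and $F\ge c_0>0$ on $\mathcal A$. The following hold with constants depending only on $B_0$, $K$ and $c_0$.

\textup{(a)} For $\frac12\le c\le2$, $\ \int_{|v|\le1}u_c^2\dd v\lesssim D+\int_{|v|\ge1}u_c^2\dd v$.

\textup{(b)} Let $\eta=\int\jv u_1^2\dd v$. There is a constant $C_*$ such that $G:=C_*\sqrt\mu\ge2\mu e^{|v|}$ and, with $W=(F-G)_+$ and $\chi=\mathbf 1_{F>G}$,
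\begin{gather}
\int h(g)\mu\dd v\lesssim D+\eta+\int|v|^2W\dd v,\label{v1}\\
\int|v|W\dd v+\Big|\int v\,\chi\,Q(F,F)\dd v\Big|\lesssim D+\eta .\label{v2}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1.} For $v\ne0$ put $k=(v-v_*)/|v-v_*|$ and
\[
\mathcal G_v=\{(v_*,\omega):v_*\in\mathcal A,\ v\cdot v_*\le0,\ |\omega\cdot k|\le\tfrac12\}.
\]
The measure of $\mathcal G_v$ is a positive constant. On $\mathcal G_v$ we have $|v-v_*|^2\ge|v|^2+16$, so $B\gtrsim\jv$. Moreover $v'$ and $v_*'$ lie at distance at least $\frac12|v-v_*|$ from both $v$ and $v_*$. Consequently
\begin{equation}\label{geomv}
|v'|,|v_*'|\ge1\ \text{ if }|v|\le1,\qquad\text{and}\qquad\mu'+\mu_*'\lesssim e^{-|v|^2/10}\ \text{ for all }v .
\end{equation}
For fixed $v$ and $\omega$, the map $v_*\mapsto v'$ is injective on $\{|\omega\cdot k|\le\frac12\}$, because $|v-v_*|=|v'-v|^2/((v'-v)\cdot\omega)$. Its Jacobian is $\frac18(1-\omega\cdot k)\ge\frac1{16}$ (cf.\ \cite{ADVW}). Replacing $\omega$ by $-\omega$ treats $v_*'$. Hence, for $\phi\ge0$,
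\begin{equation}\label{push}
\iint_{\mathcal G_v}\big(\phi(v_*)+\phi(v')+\phi(v_*')\big)\dd\omega\dd v_*\lesssim\int\phi .
\end{equation}

\smallskip
\textbf{Step 2.} We prove (a). Let $|v|\le1$ and $\eta_c=\int_{|v|\ge1}u_c^2\lesssim1$. By \eqref{geomv}, \eqref{push} and Chebyshev's inequality,
\[
u_c(v_*)^2+u_c(v')^2+u_c(v_*')^2\lesssim\eta_c
\]
on at least half of $\mathcal G_v$. Since $\mu\mu_*=\mu'\mu_*'$,
\[
\sqrt{F_*}\,u_c(v)=-q+\big(\sqrt{F'F_*'}-c^2\sqrt{\mu'\mu_*'}\big)-c\sqrt\mu\,u_c(v_*).
\]
So $c_0u_c(v)^2\lesssim q^2+\eta_c$ on that half. Integrating over it gives $u_c(v)^2\lesssim\fd(v)+\eta_c$, and (a) follows from \eqref{diss}.

\smallskip
\textbf{Step 3.} Now let $v$ be arbitrary, and note that $\eta\lesssim1$. In the same way, $u_1(v')^2+u_1(v_*')^2\lesssim\eta$ on at least half of $\mathcal G_v$. There $F'\lesssim\mu'+\eta$ and $F_*'\lesssim\mu_*'+\eta$. By \eqref{geomv}, for a large constant $C_2\ge1$,
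\[
F'F_*'\le\frac{c_0}2Y,\qquad Y(v):=C_2\big(\mu+\eta e^{-|v|^2/10}+\eta^2\big)\lesssim1 .
\]
If $F(v)\ge Y(v)$, then on this half of $\mathcal G_v$
\[
(FF_*-F'F_*')\log\frac{FF_*}{F'F_*'}\ge\frac{c_0}2F\log\frac FY .
\]
Therefore $\int\jv F\log_+(F/Y)\dd v\lesssim D$. For the set $\mathcal S=\{F\ge Ye^{\jv}\}$ this implies
\begin{equation}\label{S}
\int_{\mathcal S}F\,(\jv^2+\log_+F)\dd v\lesssim D .
\end{equation}
Define
\[
\mathcal T=\{F>3C_2\mu e^{\jv}\},\qquad\mathcal M=\mathcal T\cap\{F\le e^{-3\jv}\},\qquad\mathcal H=\mathcal T\setminus\mathcal M .
\]
On $\mathcal T$ we have $F\lesssim u_1^2$, so
\begin{equation}\label{T}
\int_{\mathcal T}\jv F\dd v\lesssim\eta .
\end{equation}
On $\mathcal T\setminus\mathcal S$, the term $C_2\mu e^{\jv}$ in $Ye^{\jv}$ is less than $F/3$. Thus $F\lesssim\eta e^{-\jv}+\eta^2e^{\jv}$ there, and in particular $\log_+F\lesssim\jv$. Since $\min(\eta^2e^{\jv},e^{-3\jv})\le\eta e^{-\jv}$, we get $F\lesssim\eta e^{-\jv}$ on $\mathcal M\setminus\mathcal S$. Together with \eqref{S}, this gives
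\begin{equation}\label{M}
\int_{\mathcal M}\jv^2F\dd v\lesssim D+\eta .
\end{equation}
Outside $\mathcal T$ we have $h(g)\mu\lesssim\jv u_1^2$ by \eqref{elem}. On $\mathcal T$ we have $h(g)\mu\lesssim F(\jv^2+\log_+F)$. Hence, by \eqref{S}--\eqref{M},
\[
\int h(g)\mu\dd v\lesssim D+\eta+\int_{\mathcal H}\jv^2F\dd v .
\]
Choose $C_*$ so that $G\ge3C_2\mu e^{\jv}$. Then $\{F>G\}\subset\mathcal T$, so $\int\jv W\lesssim\eta$. Also $\jv^2e^{|v|}G\lesssim e^{-3\jv}<F$ on $\mathcal H$, so
\begin{equation}\label{Hh}
\int_{\mathcal H}\jv^2e^{|v|}G\dd v\lesssim\eta .
\end{equation}
As $F\le W+G$, this proves \eqref{v1} and the bound on the first term of \eqref{v2}.

\smallskip
\textbf{Step 4.} It remains to bound $\int v\chi Q\dd v$. The integrals below converge absolutely, since $\iiint B\jv FF_*\lesssim K^2$. In the symmetrized weak form of $Q$, the test function enters through
\[
v'\chi'+v_*'\chi_*'-v\chi-v_*\chi_* .
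\]
This vanishes if all four indicators vanish. By conservation of momentum it only changes sign when $\chi$ is replaced by $1-\chi$. The collisional symmetries therefore give
\[
\Big|\int v\chi Q\dd v\Big|\le\iiint B\,|F'F_*'-FF_*|\,|v|\,(1-\chi)\,\mathbf 1_{\chi_*+\chi'+\chi_*'\ge1}\dd\omega\dd v_*\dd v .
\]
The region $F'F_*'\ge e^{|v|}FF_*$ contributes at most $4D$. In the remaining region,
\[
|F'F_*'-FF_*|\le e^{|v|}FF_*\le e^{|v|}GF_* .
\]
So the part where $\chi_*=1$ contributes $\lesssim\int_{\mathcal T}\langle v_*\rangle F_*\lesssim\eta$.

In the part where $\chi_*=0$, the symmetry $\omega\mapsto-\omega$ lets us assume $\chi'=1$. There $FF_*\le GG_*=G'G_*'\le F'G_*'$, and $|v|\le|v'|+|v_*'|$. Hence
\[
B|v|\,|F'F_*'-FF_*|\lesssim\langle v'\rangle^2\langle v_*'\rangle^2\min\big\{F'(F_*'+G_*'),\ e^{|v'|+|v_*'|}G'G_*'\big\}.
\]
We change to the variables $(v',v_*')$. For $v'\in\mathcal M$ we use the first bound and \eqref{M}. For $v'\in\mathcal H$ we use the second bound and \eqref{Hh}. The total is $\lesssim D+\eta$, which proves \eqref{v2}.
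\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop2}}]
Write $\delta=\delta(t-L,t+L)$ and $I=(t-1,t+2)$. Recall that $\nu\lesssim\jv$.

\smallskip
\textbf{Step 1. Particles with $|v|\ge1$.} Applying \eqref{wall2} on overlapping intervals, we find $c\ge0$ with
\begin{equation}\label{a2}
\int_{t-3-d_\Om}^{t+2}\int_{\p\Om}|a-c|^2\lesssim\delta .
\end{equation}
For $|v|\ge1$ we have $\tb\le d_\Om/|v|$, so the integral of $\nu$ along the backward characteristic is $\lesssim1$. As in \eqref{back}, for $s\in I$,
\[
u_c(s,x,v)^2\lesssim\mu\,|a(s-\tb,\xb)-c|^2+\int_{s-\tb}^s\fd .
\]
We integrate this in two ways: at $s=t$, and over $s\in I$ with the weight $\jv$. In the second case, Fubini's theorem produces a factor $d_\Om/|v|$ in the last term, which absorbs the weight. Using \eqref{cov} and \eqref{diss}, we obtain
\begin{equation}\label{fast}
\iint_{|v|\ge1}u_c(t)^2\lesssim\delta,\qquad\int_I\iint_{|v|\ge1}\jv u_c^2\lesssim\delta .
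\end{equation}
Since $\iint u_1(t)^2\le\|F(t)-\mu\|_{L^1_{x,v}}\le\e_0$, the first bound gives $|c-1|^2\lesssim\e_0$. So $\frac12\le c\le2$ if $\e_0$ is small.

\smallskip
\textbf{Step 2. A pointwise lower bound.} Since $Q\ge-\nu F$, along almost every characteristic issued from the wall we have
\begin{equation}\label{damp}
F(s,x,v)\ge\mu(v)\,J(s-\tb,\xb)\exp\Big(-\int_{s-\tb}^s\nu\Big).
\end{equation}
By Lemma \ref{lem:geo} there are finitely many regular pairs $(A,A')$ whose first sets cover $\p\Om$. Insert \eqref{damp} in the definition of $J$ and use \eqref{k}. For a.e. $x\in A$ and $s\in(t-1-d_\Om,t+2)$ this gives
\[
J(s,x)\gtrsim\int_1^2\!\!\int_{A'}J(s-\tau,y)\dd S_y\dd\tau\ge\frac{|A'|}8-C\delta .
\]
Here we used $J\ge\frac12c^2-|a-c|^2$ and \eqref{a2}. For small $\e_0$ it follows that $J\gtrsim1$. Using \eqref{damp} once more, we get $F\ge c_0$ a.e. on $I\times\Om\times\mathcal A$, with $c_0=c_0(\Om,B_0,K)>0$. Thus Lemma \ref{lem:v} applies for a.e. $(s,x)\in I\times\Om$.

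\smallskip
\textbf{Step 3. Slow particles.} Lemma \ref{lem:v}(a) and \eqref{fast} give $\int_I\iint\jv u_c^2\lesssim\delta$. By conservation of mass, $\sqrt{F(s)}$ and $\sqrt\mu$ have the same norm in $L^2_{x,v}$. So $|c-1|\,|\Om|^{1/2}\le\|u_c(s)\|_{L^2_{x,v}}$ for every $s$, and hence $|c-1|^2\lesssim\delta$. We may therefore replace $c$ by $1$:
\begin{equation}\label{hell}
\int_I\int_\Om\eta\dd x\dd s+\int_I\int_{\p\Om}|a-1|^2\dd S\dd s\lesssim\delta .
\end{equation}

\smallskip
\textbf{Step 4. The far tail.} We first bound the traces of $W=(F-G)_+$. Recall that $G/\mu\ge2e^{|v|}$. On $\gamma_-$ this gives $W\le\mu(J-2)_+$. On $\gamma_+$, \eqref{elem} gives $|v|g\le Jh(g/J)+J|v|e^{|v|}$, and thus
\[
|v|W\le\mu Jh(g/J)+\mu|v|e^{|v|}(J-2)_+ .
\]
As $(J-2)_+\lesssim|a-1|^2$, we conclude that at almost every point of the wall
\begin{equation}\label{trW}
\int_{\R^3}|v|\,W\,|n\cdot v|\dd v\lesssim E+|a-1|^2 .
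\end{equation}
Since $G$ depends only on $v$, (S1) gives $(\p_t+v\cdot\nabla_x)W=\chi Q(F,F)$. Place the origin in $\Om$. Let $\zeta\in C_c^\infty(I)$ be a translate of a fixed nonnegative cutoff, with $\zeta=1$ on $[t,t+1]$. Testing with $\zeta(s)\,x\cdot v$ yields
\[
\int\zeta\iint|v|^2W=-\int\zeta'\iint(x\cdot v)W-\int\zeta\int_\Om x\cdot\!\int v\chi Q\dd v+\int\zeta\int_{\p\Om}\int(x\cdot v)\,W\,(n\cdot v)\dd v .
\]
All terms are absolutely convergent by \eqref{K} and \eqref{trW}. By \eqref{v2}, \eqref{hell} and \eqref{trW}, the right side is $\lesssim\delta$. Integrating \eqref{v1} over $[t,t+1]\times\Om$ now gives \eqref{EEP}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:id}}]
In view of (S3), it suffices to prove $H_0\le H(t)+\delta(0,t)$.

\smallskip
\textbf{Step 1.} Let $T_m(y)=\max(-m,\min(y,m))$ and $h_m(z)=\int_1^zT_m(\log y)\dd y$. Then $h_m$ is $C^1$ and Lipschitz, $0\le h_m\uparrow h$, and $h-h_m$ is convex. By \eqref{K} and \eqref{wall2}, both $Q(F,F)$ and the traces of $F$ are integrable on finite time intervals. So we may integrate the equation for $\mu h_m(g)$. By Jensen's inequality for $h-h_m$,
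\[
c_\mu^{-1}\Big(\int h_m(g)\dd\sigma_x-h_m(J)\Big)\le E .
\]
Writing $\ell=\log g$ and $\psi=T_m(\ell)$, we obtain
\begin{equation}\label{trunc}
\iint\mu h_m(g(0))\le H(t)+\int_0^t\!\!\int_{\p\Om}E+\frac12\int_0^t\!\!\int_\Om\iiint_{FF_*>F'F_*'}B\,(FF_*-F'F_*')(\psi+\psi_*-\psi'-\psi_*').
\end{equation}
On the domain of the last integral, all four values of $F$ are positive almost everywhere, because $D<\infty$. As $m\to\infty$, its last factor tends to $\Lambda:=\ell+\ell_*-\ell'-\ell_*'>0$. With $\Lambda$ in place of that factor, the last term equals $\int_0^t\int_\Om D$. By Fatou's lemma, it remains to bound the integrand from above by an integrable function independent of $m$.

\smallskip
\textbf{Step 2.} The function $T_m$ is odd, nondecreasing, $1$-Lipschitz, and subadditive on $\R_+$. Hence
\[
T_m(y)+T_m(z)-T_m(y+z)\le2\min(|y|,|z|),\qquad T_m(y+z)-T_m(y)-T_m(z)\le y_-+z_- .
\]
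It follows that
\[
\psi+\psi_*-\psi'-\psi_*'\le\Lambda+2\min(|\ell|,|\ell_*|)+(\ell')_-+(\ell_*')_- .
\]
The contribution of $\Lambda$ is integrable by (S3). Next,
\[
BFF_*\min(|\ell|,|\ell_*|)\le B_0\big(|v|F\cdot F_*|\ell_*|+|v_*|F_*\cdot F|\ell|\big).
\]
This is integrable by \eqref{K}, since $F|\ell|\le\mu h(g)+F+\mu$. Finally, where $(\ell')_-\le2\Lambda$, the contribution of $(\ell')_-$ is at most twice that of $\Lambda$. Where $(\ell')_->2\Lambda$,
\[
FF_*\,(\ell')_-=e^\Lambda F'F_*'\,(\ell')_-\le\mu'F_*'\,(\ell')_-e^{-(\ell')_-/2}\le\mu'F_*',
\]
and $B\mu'F_*'$ is integrable. The term $(\ell_*')_-$ is treated in the same way. Letting $m\to\infty$ in \eqref{trunc} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
By Lemma \ref{lem:id}, $H$ is nonincreasing and $\delta(s,t)=H(s)-H(t)$. Let $\mathcal N$ be the set of $t\ge L$ at which one of the two smallness assumptions of Proposition \ref{prop2} fails. By Chebyshev's inequality and Theorem \ref{thm1},
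\[
|\mathcal N|\le\frac{2LH_0}{\e_0}+\exp\Big(\frac{C(1+H_0)}{\e_0}\Big).
\]
For $t\ge L$ outside $\mathcal N$, \eqref{EEP} gives $H(t+L)\le C_3\big(H(t-L)-H(t+L)\big)$. That is,
\[
H(t+L)\le\vartheta H(t-L),\qquad\vartheta:=\frac{C_3}{1+C_3}<1 .
\]
Averaging over $s\in[L,3L)$, we find $s$ such that at most $|\mathcal N|/(2L)$ of the times $s+2Lj$, $j\ge0$, lie in $\mathcal N$. At least $t/(2L)-2$ of the adjacent intervals $[s+2Lj-L,s+2Lj+L]$ are contained in $[0,t]$. Hence
\[
H(t)\le H_0\,\vartheta^{(t-|\mathcal N|-4L)/(2L)} .
\]
This is the second inequality in \eqref{main2}, with $\lambda=\frac1{2L}\log(1/\vartheta)$. The first is the Csisz\'ar--Kullback--Pinsker inequality.
\end{proof}

\end{document}
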